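# A Brenier theorem for martingale transport in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** The martingale transport problem asks to minimize $\mathbb E[c(X,Y)]$ over all martingales $(X,Y)$ with prescribed marginal laws. On the real line, Beiglböck and Juillet found smooth costs for which the optimizer is unique and, for an atomless initial law, lives on two graphs. In higher dimension the conditional supports of an optimizer may be affinely dependent, and the known proofs of uniqueness break down.

We introduce a twist condition for smooth costs in the plane. Under this condition the optimizer is unique for every absolutely continuous initial law and every target law. It lives on *four* graphs: a particle is split at most among the vertices of a triangle and its orthocenter. The complex cubic $\operatorname{Re}(y-x)^3$ is a limiting case and leads to a planar version of the left-curtain coupling.

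In the opposite direction, we show that in dimension five and higher uniqueness fails for every smooth function of the distance. This disproves the uniqueness conjecture of Ghoussoub, Kim and Lim.

## 1. Introduction

### 1.1. The martingale transport problem

Throughout, $\mu$ and $\nu$ are probability measures on $\mathbb R^d$ in convex order, with finite third moments. We write $\Pi_M(\mu,\nu)$ for the set of couplings $\pi$ of $\mu$ and $\nu$ whose disintegration $(\pi_x)_x$ satisfies $\int y\,d\pi_x(y)=x$ for $\mu$-a.e. $x$. This set is weakly compact, and it is nonempty by Strassen's theorem. We study the problem

$$\text{Minimize}\quad \int c(x,y)\,d\pi(x,y)\quad\text{subject to}\quad \pi\in\Pi_M(\mu,\nu). \tag{1}$$

A minimizer exists whenever $c$ is continuous and of at most cubic growth. We call two costs *equivalent* if their difference is the sum of a function of $y$ and a function which is affine in $y$ for each $x$. When these terms are integrable, equivalent costs have the same minimizers.

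### 1.2. Summary of earlier work

Brenier's theorem [8] provides a smooth cost for which the classical transport problem has a unique solution, given by a map, as soon as the initial law is absolutely continuous. Nothing is required of the target.

Beiglböck and Juillet [6] obtained the martingale counterpart for $d=1$; see also [12]. Their left-curtain coupling is the only minimizer for the cost $(y-x)^3$, and for costs such as $\varphi(x)y^2$ with $\varphi$ positive and strictly decreasing. If $\mu$ has no atoms, it is concentrated on two graphs.

In dimension $d$, the natural hope was that $\pi_x$ is supported by at most $d+1$ affinely independent points. Its weights would then be determined by its barycenter, and uniqueness would follow by considering the half sum of two minimizers [6, Lemma 5.6]. Ghoussoub, Kim and Lim [11, Conjecture 2] conjectured this structure, and with it uniqueness, for the cost $|x-y|$ when $\mu$ is absolutely continuous and $\mu\wedge\nu=0$. They proved it for discrete targets, and Lim [15] treated radially symmetric marginals.

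De March [9] showed that the structural part of the conjecture is false. He also showed that in even dimension $d+2$ points occur for essentially all smooth costs. The minimizers in his examples are unique, so the question of uniqueness remained open.

Canonical martingale couplings in $\mathbb R^d$ have been obtained from functionals which are nonlinear in $\pi_x$ [2, 3]. For the linear problem (1) with $d\ge2$, we know of no earlier smooth cost whose minimizer is unique for all absolutely continuous $\mu$.

### 1.3. A twist condition in the plane, main results

Let $d=2$. Consider a $C^2$ map $S$ of at most linear growth from $\mathbb R^2$ to the symmetric $2\times2$ matrices, and the cost

$$c_S(x,y)=-\langle S(x)(y-x),\,y-x\rangle .$$

**Definition 1.1.** The map $S$ is *twisted* if the following hold.

- **(T1)** The differential $DS(x)$ is injective for every $x$.
- **(T2)** For every $x$ there is a positive definite matrix $M_x$ such that $x$ is the only minimizer of $x'\mapsto\operatorname{tr}(M_xS(x'))$.
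- **(T3)** For all $x$ and $v\neq0$, the function $t\mapsto\langle S(x+tv)v,v\rangle$ has no degenerate critical point.

It is *weakly twisted* if it satisfies (T1), and (T2) with "a minimizer" in place of "the only minimizer".

Examples are easily given after identifying $\mathbb R^2$ with $\mathbb C$. Let

$$\langle S(x)z,z\rangle=\operatorname{Re}(xz^2)+\varphi(x)|z|^2,\qquad D^2\varphi>0,\quad|\nabla\varphi|<1, \tag{2}$$

for instance with $\varphi(x)=\sqrt{1+|x|^2}$. Conditions (T1) and (T3) are clear. To check (T2), encode a symmetric matrix $M$ of trace one by $w=M_{11}-M_{22}+2iM_{12}$. Then $M$ is positive definite exactly when $|w|<1$, and $\operatorname{tr}(MS(x'))=\operatorname{Re}(x'w)+\varphi(x')$. It suffices to take $\bar w=-\nabla\varphi(x)$.

**Definition 1.2.** Let $M$ be positive definite. An *$M$-quadruple* consists of the vertices of a triangle and an interior point $h$, its *center*, such that the probability measure on the vertices with barycenter $h$ has covariance matrix proportional to $M$.

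For $M=I$, the triangle is acute and $h$ is its orthocenter. In general the same is true for the Euclidean structure defined by $M^{-1}$.

**Theorem 1.3 (Brenier theorem in the plane).** *Let $S$ be twisted, let $\mu$ be absolutely continuous and let $\nu$ be arbitrary. Then problem (1) for the cost $c_S$ has a unique minimizer $\pi$. For $\mu$-a.e. $x$, the support of $\pi_x$ is affinely independent or is an $M_x$-quadruple. In particular, $\pi$ is concentrated on the graphs of four Borel maps.*

No irreducibility is assumed. The number four cannot be lowered (Section 6), so uniqueness does not follow from the shape of the supports alone. The reason for it is that *the center of a quadruple receives mass from only one point*.

We next consider the limiting case $\varphi=0$ of (2). Up to a factor $3$, it is equivalent to the translation invariant cost $\operatorname{Re}(y-x)^3$, the complex version of the cost in [6]. The skewness values

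$$\mathcal K=\Big\{\int(y-x)^3\,d\pi:\ \pi\in\Pi_M(\mu,\nu)\Big\}$$

form a compact convex subset of $\mathbb C$. On the real line, $\mathcal K$ is an interval whose endpoints correspond to the left- and right-curtain couplings.

Call a planar set *thin* if it is covered by countably many rotated graphs of Lipschitz functions. Vanishing on thin sets is a hypothesis of the kind used in McCann's form of Brenier's theorem [16].

**Theorem 1.4 (Planar curtain couplings).** *Let $\mu$ be absolutely continuous and let $\nu$ vanish on thin sets. Then each extreme point of $\mathcal K$ is attained by exactly one $\pi\in\Pi_M(\mu,\nu)$. For $\mu$-a.e. $x$, the support of $\pi_x$ is affinely independent or is an $I$-quadruple.*

For this cost, suprema of harmonic quadratic polynomials play the part of Brenier's convex functions. A *system* is a family $(p_x)_{x\in A}$, $A\subseteq\mathbb C$, of polynomials

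$$p_x(y)=\operatorname{Re}(xy^2)+\ell_x(y),\qquad \ell_x\text{ real affine}.$$

Its *potential* is $\psi=\sup_{x\in A}p_x$. We say that $\pi$ is *generated by a potential* if there is a system such that, for $\mu$-a.e. $x$, we have $x\in A$ and $\pi_x(\{p_x=\psi\})=1$.

Following [3], the pair $(\mu,\nu)$ is *irreducible* if for all Borel sets $A,B$ with $\mu(A)>0$ and $\nu(B)>0$, some martingale coupling charges $A\times B$.

**Theorem 1.5 (Potentials).** *Let $(\mu,\nu)$ be irreducible and let both measures vanish on thin sets. Then the cost $\operatorname{Re}(y-x)^3$ has a unique minimizer. It is generated by a potential, and its conditional supports are as in Theorem 1.4. If $\operatorname{spt}\mu$ is a compact subset of the interior of $\operatorname{conv}(\operatorname{spt}\nu)$, no other martingale coupling is generated by a potential.*

By a linear change of variables, the uniqueness statement extends to every cubic form in $y-x$ with three distinct real linear factors.

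### 1.4. Functions of the distance

Our last result answers the uniqueness question of [11] in the negative.

**Theorem 1.6.** *Let $d\ge5$ and $c(x,y)=f(|x-y|)$, where $f$ is $C^2$ on $]0,\infty[$. There exist $\mu,\nu$ in convex order with disjoint compact supports such that $\mu$ has a smooth density and problem (1) has infinitely many minimizers. This applies in particular to $c(x,y)=|x-y|$.*

The target $\nu$ in this construction has a singular part. We do not settle uniqueness for $|x-y|$ in dimensions two to four, or when both marginals are absolutely continuous. We also do not know whether Theorem 1.3 has an analogue for smooth costs in dimension $d\ge3$; see Remark 4.2.

### 1.5. Organization of the paper

Section 2 recalls the variational lemma and proves two elementary facts. In Section 3 we determine the conditional supports of minimizers. Uniqueness is proved in Section 4. Section 5 treats the cubic cost, Section 6 contains examples, and Section 7 is devoted to Theorem 1.6.

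## 2. The variational lemma and two auxiliary results

In Sections 2–6 we have $d=2$. If $S$ is weakly twisted, then $M_x$ is orthogonal to the two-dimensional range of $DS(x)$. As the symmetric matrices form a space of dimension three, a symmetric matrix $C$ satisfies

$$\operatorname{tr}(DS(x)[k]\,C)=0\ \text{ for all }k\quad\Longleftrightarrow\quad C\in\mathbb RM_x. \tag{3}$$

### 2.1. The variational lemma

Two finitely supported measures on $\mathbb R^2\times\mathbb R^2$ are *competitors* if they have the same marginals and the same conditional barycenters given the first coordinate. The next statement is [6, Lemma 1.11] on the line. For arbitrary dimension see [4, 17].

**Lemma 2.1.** *Let $c$ be continuous and of at most cubic growth, and let $\pi$ be a minimizer of (1). There is a Borel set $\Gamma$ with $\pi(\Gamma)=1$ such that no finitely supported measure on $\Gamma$ has a competitor of smaller cost.*

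Given $\pi$ and $\Gamma$, we put $\Gamma_x=\{y\in\operatorname{spt}\pi_x:(x,y)\in\Gamma\}$. We fix a Borel set $A$ of full $\mu$-measure on which $\pi_x$ has barycenter $x$ and $\pi_x(\Gamma_x)=1$. For $x\in A$, the set $\Gamma_x$ is dense in $\operatorname{spt}\pi_x$, and $x$ lies in the relative interior of $\operatorname{conv}\Gamma_x$.

For $G\subseteq\mathbb R^2$, let $\mathcal V(G,\xi)$ be the set of covariance matrices of the finitely supported probability measures on $G$ with barycenter $\xi$. Exchanging two such measures between $x$ and $x'$ produces a competitor. For the cost $c_S$ we therefore have, for all $x,x'\in A$ and all $\xi$,

$$\operatorname{tr}\big[(S(x')-S(x))(C-C')\big]\le0,\qquad C\in\mathcal V(\Gamma_x,\xi),\ C'\in\mathcal V(\Gamma_{x'},\xi). \tag{4}$$

### 2.2. Thin sets

If $L\neq0$ is a linear form and

$$|L(x'-x)|\le\tfrac12\|L\|\,|x'-x|\qquad\text{for all }x,x'\in E, \tag{5}$$

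then $E$ lies in a rotated Lipschitz graph. The following lemma is a variant of the fact that monotone maps are single-valued outside a thin set [1]. It takes the place of [6, Lemma 3.2].

**Lemma 2.2.** *Let $S$ be weakly twisted and $E\subseteq\mathbb R^2$. For $x\in E$ let $\mathcal V_x$ be a set of symmetric matrices and let $b_x\in\mathbb R^n$. Assume that*

$$\operatorname{tr}\big[(S(x')-S(x))(C-C')\big]\le|b_x-b_{x'}|\,|x-x'|$$

*for all $x,x'\in E$, $C\in\mathcal V_x$ and $C'\in\mathcal V_{x'}$. Then $\mathcal V_x-\mathcal V_x\subseteq\mathbb RM_x$ for all $x\in E$ outside a thin set.*

*Proof.* For each exceptional $x$ choose $C_x,\tilde C_x\in\mathcal V_x$ with $C_x-\tilde C_x\notin\mathbb RM_x$, and consider the tuple $(x,b_x,C_x,\tilde C_x)$. Fix one such tuple, with first entry $x^0$. By Lindelöf's theorem it suffices to show that the points whose tuples are close to this one form a thin set.

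By (3), the form $L(k)=\operatorname{tr}(DS(x^0)[k](C_{x^0}-\tilde C_{x^0}))$ is nonzero. Let $x,x'$ have tuples close to the fixed one. Apply the assumption to $(C_x,\tilde C_{x'})$ and to $(\tilde C_x,C_{x'})$. The left-hand sides equal $L(x'-x)$ and $-L(x'-x)$, up to an arbitrarily small multiple of $|x'-x|$. The right-hand side is also such a multiple. Hence (5) holds. ∎

### 2.3. Orthocenters

The geometry behind the next lemma is the theorem of Brianchon and Poncelet: a rectangular hyperbola through the vertices of a triangle contains its orthocenter.

**Lemma 2.3.** *Let $M$ be positive definite and let $\xi$ lie in the relative interior of $\operatorname{conv}G$. If $\mathcal V(G,\xi)-\mathcal V(G,\xi)\subseteq\mathbb RM$, then $G$ is affinely independent or is an $M$-quadruple.*

*Proof.* After a linear change of variables, $M=I$. Call a finitely supported signed measure $\sigma$ on $G$ a *relation* if it annihilates the affine functions. Since $\xi$ is in the relative interior, there is a finitely supported probability measure $\alpha$ on $G$ with barycenter $\xi$ which charges every point of $\operatorname{spt}\sigma$. Comparing $\alpha$ with $\alpha+t\sigma$ for small $t$, we obtain

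$$\int yy^{T}\,d\sigma\in\mathbb RI. \tag{6}$$

Thus relations annihilate all harmonic polynomials of degree two.

Three collinear points would give a matrix of rank one in (6), so $G$ contains no such points. If $G$ has at most three points, we are done.

Otherwise, let $y_1,\dots,y_4\in G$ be distinct. They carry a relation $\sigma$ with four nonzero weights. Multiply an affine equation of the line $y_1y_2$ by an affine equation of its perpendicular through $y_3$. The product is harmonic and vanishes at $y_1,y_2,y_3$, hence also at $y_4$. So $y_4$ lies on the altitude through $y_3$, and by symmetry it is the orthocenter of $y_1y_2y_3$. It follows that $G$ has exactly four points.

Suppose that $\sigma$ has two positive and two negative weights. Then the matrix in (6) is the difference of two positive semidefinite matrices of rank one with different ranges. Such a matrix is indefinite, which is impossible. Hence $\sigma$ is a multiple of $\alpha-\delta_h$, where $h\in G$ and $\alpha$ is a probability measure charging the other three points. By (6), the covariance of $\alpha$ is proportional to $I$. ∎

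## 3. Structure of the optimal couplings

In this section $S$ is weakly twisted, $\pi$ is a minimizer for $c_S$, and $A,\Gamma_x$ are as in Section 2.1.

### 3.1. Supports which span the plane

The first order condition underlying the next proposition appears, for general costs, in [9, 11].

**Proposition 3.1.** *For all $x\in A$ outside a thin set, $\Gamma_x$ is contained in a line, consists of three points, or is an $M_x$-quadruple.*

*Proof.* For $\xi\in\mathbb Q^2$, apply Lemma 2.2 with $\mathcal V_x=\mathcal V(\Gamma_x,\xi)$ and $b_x=0$. Its assumption is (4). Discard the resulting countably many thin sets. If $\Gamma_x$ is not contained in a line, some $\xi\in\mathbb Q^2$ is interior to its convex hull, and Lemma 2.3 applies. ∎

### 3.2. Supports contained in a line

Inequality (4) gives no information on two segments which do not meet. We will use the density theorem to find segments which do.

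Let $E$ be the set of $x\in A$ such that $\operatorname{spt}\pi_x$ has at least three points and lies in a line $l_x=x+\mathbb Rv_x$. Let $E_0$ be the part of $E$ where $\langle DS(x)[v_x]v_x,v_x\rangle=0$, and let $E_1=E\setminus E_0$. These sets are Borel.

**Proposition 3.2.** *The set $E_1$ is Lebesgue negligible. If (T3) holds, so is $E_0$.*

*Proof.* Fix $i\in\{0,1\}$. For each $x\in E_i$ choose three points of $\Gamma_x$, listed in their order on $l_x$, such that $x$ is strictly between the outer two. Fix one resulting tuple $(x^0,y_1,y_2,y_3)$. By Lindelöf's theorem it suffices to find $r>0$ such that the Borel set

$$E'=\{x\in E_i:\ |x-x^0|<r,\ \pi_x(B(y_j,r))>0\text{ for }j=1,2,3\}$$

is negligible.

Put $v=v_{x^0}$ and $L(k)=\langle DS(x^0)[k]v,v\rangle$. Since $vv^T\notin\mathbb RM_{x^0}$, (3) gives $L\ne0$. Choose $e$ not parallel to $v$ with $L(e)\neq0$, and use the coordinates $(s,t)$ for the point $x^0+sv+te$. Choose $\delta>0$ such that $[-2\delta,2\delta]\times\{0\}$ lies strictly between $y_1$ and $y_3$.

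For $x\in E'$ let $m(x)$ be the slope of $l_x$ in these coordinates. It tends to $0$ uniformly as $r\to0$. We always take $r$ so small that $|m|\le1$ and $|s|<\delta$ on $E'$.

*Step 1. Given $\varepsilon>0$, the following holds for small $r$. If $x,x'\in E'$ and $l_x,l_{x'}$ have a common point in the strip $\{|s|\le2\delta\}$, then*

$$|L(x'-x)|\le\varepsilon|x'-x|. \tag{7}$$

Let $\xi=(s,t)$ be the common point. Pick a point of $\Gamma_x$ in each disc $B(y_j,r)$. There is a probability measure with barycenter $\xi$ on the outer two of these points, and another one on two consecutive points. Denote their covariances by $C^+$ and $C^-$. Define $C'^\pm$ in the same way from $\Gamma_{x'}$.

As $r\to0$, both $C^\pm$ and $C'^\pm$ are uniformly close to $u^\pm(s)vv^T$, the corresponding covariances for the points $y_1,y_2,y_3$ and the barycenter $(s,0)$. The function $u^+-u^-$ is continuous and strictly positive on $[-2\delta,2\delta]$. Applying (4) to $(C^+,C'^-)$ and to $(C^-,C'^+)$ gives (7).

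*Step 2. The case $i=1$.* Here $L(v)\ne0$. Choose $\varepsilon$ and $r$ such that Step 1 applies and $|L(k)|>\varepsilon|k|$ for $k=e$ and for all the vectors $k=v+m(x)e$, $x\in E'$.

Suppose that $E'$ has positive measure. By Fubini's theorem and the density theorem, there is a density point $(s_*,t_*)$ of $E'$ such that $t_*$ is a density point of the section $J=\{t:(s_*,t)\in E'\}$. Write $m(t)$ for $m(s_*,t)$.

By Step 1, the lines belonging to distinct points of this section do not meet in $\{|s-s_*|\le\delta\}$. Hence $|m(t)-m(t')|\le|t-t'|/\delta$ on $J$. For $|u|\le\delta/2$, the map $t\mapsto t+um(t)$ therefore shrinks distances by a factor of at most two. Consequently, for small $\rho$, the set

$$\Sigma_\rho=\{(s_*+u,\ t+um(t)):\ 0<|u|\le\rho,\ t\in J,\ |t-t_*|\le\rho\}$$

has area at least $\rho^2$ in the coordinates $(s,t)$. It lies in the square of side $4\rho$ centered at $(s_*,t_*)$, so it meets $E'$ when $\rho$ is small.

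We have found distinct $x,x'\in E'$ with $x'\in l_x$. Both lines pass through $x'$, so (7) holds. But $x'-x$ is parallel to $v+m(x)e$, which contradicts the choice of $\varepsilon$.

*Step 3. The case $i=0$.* Here $L(v)=0$. The $C^1$ function

$$n(x,m)=\langle DS(x)[v+me]\,(v+me),\,v+me\rangle$$

satisfies $n(x,m(x))=0$ on $E'$. By (T3), its derivative with respect to $x$ in the direction $v$ is nonzero at $(x^0,0)$. The mean value theorem gives $\kappa,\eta_0>0$ such that, for $0<\eta\le\eta_0$ and small $r$,

$$x,x'\in E',\quad x'-x=u(v+\eta e)\quad\Longrightarrow\quad|m(x')-m(x)|\ge\kappa|u|.$$

Fix $\eta=\min(\eta_0,\kappa\delta/2)$ and $\varepsilon<\eta|L(e)|/|v+\eta e|$. Take $r$ so small that Step 1 applies and $|m|\le\eta$ on $E'$.

Suppose that $x,x'$ are as above with $u\neq0$. At the abscissa of $x'$, the ordinates of $l_x$ and $l_{x'}$ differ by at most $2\eta|u|$. The lines thus meet within $2\eta/\kappa\le\delta$ of this abscissa, and (7) holds. This contradicts the choice of $\varepsilon$.

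So every line parallel to $v+\eta e$ contains at most one point of $E'$, and $E'$ is negligible. ∎

## 4. Uniqueness of the optimal coupling

We extend the half sum argument to supports with one affine relation.

**Lemma 4.1.** *Let $\pi,\pi'\in\Pi_M(\mu,\nu)$ and $G_x=\operatorname{spt}(\pi_x+\pi'_x)$. Assume that there are Borel sets $A,N$ with $\mu(A)=1$ and $\nu(N)=0$ such that:*

1. *For $x\in A$, the set $G_x$ is affinely independent, or consists of the vertices of a triangle and an interior point $h(x)$.*
2. *If $x\neq x'$ are both of the second kind and $h(x)\notin N$, then $h(x)\notin G_{x'}$.*

*Then $\pi=\pi'$.*

*Proof.* After removing a null set from $A$, we may assume that $\sigma_x=\pi_x-\pi'_x$ annihilates the affine functions and that $(\pi_x+\pi'_x)(N)=0$ for all $x\in A$. Let $A_4\subseteq A$ be the set of points of the second kind. Then $\sigma_x=0$ on $A\setminus A_4$. On $A_4$ the point $h(x)$ is an atom of $\pi_x+\pi'_x$, so $h(x)\notin N$.

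The map $h$ is Borel by the Lusin–Novikov theorem, and it is injective by assumption 2. For a Borel set $B\subseteq A_4$, the image $h(B)$ is therefore Borel [13, Theorems 15.1 and 18.10]. For $x\in A_4$, the set $G_x\cap h(B)$ equals $\{h(x)\}$ if $x\in B$ and is empty otherwise. Since $\pi$ and $\pi'$ have the same second marginal,

$$0=\int\sigma_x(h(B))\,d\mu(x)=\int_B\sigma_x(\{h(x)\})\,d\mu(x).$$

Hence $\sigma_x(\{h(x)\})=0$ almost everywhere on $A_4$. The other three points are affinely independent, so $\sigma_x=0$. ∎

*Proof of Theorem 1.3.* Thin sets are Lebesgue negligible. Propositions 3.1 and 3.2 thus show that the conditional supports of every minimizer have the stated form. Being finite, they coincide with the sets $\Gamma_x$. The four Borel maps are provided by the Lusin–Novikov theorem.

Let $\pi,\pi'$ be minimizers, and take $A,\Gamma_x$ for the minimizer $(\pi+\pi')/2$. Suppose that $\Gamma_x$ is an $M_x$-quadruple whose center $h$ belongs to $\Gamma_{x'}$. Then $\mathcal V(\Gamma_x,h)$ contains a positive multiple of $M_x$, and $\mathcal V(\Gamma_{x'},h)$ contains $0$. By (4),

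$$\operatorname{tr}(M_xS(x'))\le\operatorname{tr}(M_xS(x)).$$

Condition (T2) forces $x'=x$. Lemma 4.1 applies with $N=\varnothing$ and gives $\pi=\pi'$. ∎

**Remark 4.2.** In $\mathbb R^d$, the orthogonal complement of the range of $DS(x)$ has dimension at least $d(d-1)/2$. For $d\geq3$ it contains indefinite matrices, so (3) cannot hold. This is why the argument is confined to the plane.

## 5. The complex cubic cost

In this section $\langle S(x)z,z\rangle=\operatorname{Re}(xz^2)$. This map is weakly twisted with $M_x=I$. The costs $\operatorname{Re}(y-x)^3$, $-3\operatorname{Re}(xy^2)$ and $3c_S$ are equivalent. The strict inequality in (T2) is no longer available, and we use potentials in its place.

### 5.1. Contact sets

For a system $(p_x)_{x\in A}$ with potential $\psi$, put $K_x=\{p_x=\psi\}$. This set is closed, because $\psi$ is lower semicontinuous. Note that $p_{x'}-p_x$ is nonpositive on $K_x$ and nonnegative on $K_{x'}$.

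**Lemma 5.1.** *For every system there are thin sets $N_1,N_2$ with the following properties.*

1. *If $x\in A\setminus N_1$, $G\subseteq K_x$ and $x$ is in the relative interior of $\operatorname{conv}G$, then $G$ is affinely independent or is an $I$-quadruple.*
2. *If $K_x$ contains an $I$-quadruple with center $h\notin N_2$, then $h\notin K_{x'}$ for all $x'\neq x$.*

*Proof.* (1) Let $D=p_{x'}-p_x$, $C\in\mathcal V(K_x,x)$ and $C'\in\mathcal V(K_{x'},x')$. Integrating $D$ against the corresponding measures gives

$$D(x)+\operatorname{tr}[(S(x')-S(x))C]\le0\le D(x')+\operatorname{tr}[(S(x')-S(x))C'].$$

On each bounded part of $A$ we have $D(x')-D(x)\le|b_x-b_{x'}||x-x'|$, where $b_x$ is a fixed multiple of the coefficient vector of $p_x$. Lemmas 2.2 and 2.3 give the claim.

(2) Let $N_2$ be the set of $y$ at which two polynomials $P_y,Q_y$ of the system touch $\psi$ with different gradients. For $y,y'\in N_2$ we have

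$$(P_y-Q_{y'})(y')\le0\le(P_y-Q_{y'})(y).$$

Fix $y^0\in N_2$, and let $L\ne0$ be the differential of $P_{y^0}-Q_{y^0}$ at $y^0$. If the triples $(y,P_y,Q_y)$ and $(y',P_{y'},Q_{y'})$ are close to that of $y^0$, the display gives $L(y'-y)\le\frac12\|L\||y'-y|$. Exchanging $y$ and $y'$ yields (5). By Lindelöf's theorem, $N_2$ is thin.

Suppose now that $h\in K_{x'}$. Then $D=p_{x'}-p_x$ vanishes at $h$ together with its gradient, so

$$D(y)=\operatorname{Re}\big((x'-x)(y-h)^2\big).$$

This function is nonpositive at the three vertices. Its integral against the measure of Definition 1.2 is zero. Hence it vanishes at the vertices, and thus on three distinct lines through $h$. This is possible only if $x'=x$. ∎

The next lemma is a form of the compactness argument in [6, Appendix A] and [11].

**Lemma 5.2.** *Let $U$ be an open disc, and for $x\in A$ let $G_x$ be a set with $U\subseteq\operatorname{conv}G_x$. Let $(p^i_x)_{x\in A}$ be a net of systems such that*

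$$\limsup_i\,(p^i_{x'}-p^i_x)(y)<\infty\qquad\text{for all }x,x'\in A,\ y\in G_x.$$

*Then there is a system with $p_{x'}-p_x\le\limsup_i(p^i_{x'}-p^i_x)$ everywhere, for all $x,x'\in A$.*

*Proof.* Fix $x_0\in A$. Subtracting $\ell^i_{x_0}$ from all the $p^i_x$, we may assume that $\ell^i_{x_0}=0$. Then $\ell^i_x$ is eventually bounded above at each point of $G_{x_0}$, and eventually bounded below at each point of $G_x$. It is therefore eventually bounded at each point of $U$, and so are its coefficients. Take limits along an ultrafilter which refines the filter of tails. ∎

### 5.2. Proof of Theorem 1.4

An extreme point of $\mathcal K$ is an endpoint of the intersection of $\mathcal K$ with a supporting line. After a rotation of the plane, the couplings which attain it are thus those which first minimize $\int\operatorname{Re}(y-x)^3d\pi$ and then, for one choice of sign, minimize $\pm\int\operatorname{Im}(y-x)^3d\pi$. Let $\pi$ be such a coupling, and take $A,\Gamma_x$ for the first cost.

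*The supports.* By Propositions 3.1 and 3.2, it remains to examine the three directions $v$ with $\operatorname{Re}v^3=0$. Let $\pi^v$ be the restriction of $\pi$ to those $x$ for which $\pi_x$ is concentrated on $x+\mathbb Rv$.

The integral of $(\operatorname{Im}(\bar v(y-x)))^2$ against a martingale coupling depends only on its marginals. Hence all martingale couplings with the marginals of $\pi^v$ move parallel to $v$, and their first cost is zero. It follows that $\pi^v$, if nonzero, minimizes the second cost for its own marginals.

The second cost corresponds to the weakly twisted map given by $\pm\operatorname{Im}(xz^2)$, and $\operatorname{Im}v^3\neq0$. The first assertion of Proposition 3.2 shows that $\pi^v_x$ is almost always supported by at most two points.

*Uniqueness.* Let $\pi$ be the half sum of two couplings which attain the extreme point. For a disc $U$ with rational center and radius, put $A_U=\{x\in A:U\subseteq\operatorname{conv}\Gamma_x\}$.

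Let $F$ be a finite set of pairs $(x,y)$ with $x\in A_U$ and $y\in\Gamma_x$, and let $X_F,Y_F$ be its projections. The counting measure on $F$ maximizes $\int\operatorname{Re}(xy^2)$ among its competitors. Linear programming duality provides a system $(p^F_x)_{x\in X_F}$ and a function $\psi^F$ such that $p^F_x(y)\le\psi^F(y)$ on $X_F\times Y_F$, with equality on $F$. Extend this system arbitrarily to $A_U$.

Apply Lemma 5.2 to the net indexed by $F$, with $G_x=\Gamma_x$. We obtain a system on $A_U$ with $\Gamma_x\subseteq K_x$. Let $N_2^U$ be its thin set from Lemma 5.1, and let $N$ be a Borel $\nu$-null set containing all the $N_2^U$.

Suppose that $x\ne x'$, that $\Gamma_x,\Gamma_{x'}$ are quadruples, and that the center $h$ of $\Gamma_x$ lies in $\Gamma_{x'}$. The two triangles then contain a common rational disc $U$, and Lemma 5.1(2) gives $h\in N$. We conclude by Lemma 4.1. ∎

### 5.3. Proof of Theorem 1.5

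We first show that every minimizer $\pi$ is generated by a potential. The argument is in the spirit of [7, 10].

Let $B$ be a rational disc with $\nu(B)>0$. Using countable convex combinations, we find a martingale coupling $\pi'$ which maximizes $\mu(\{x:\pi'_x(B)>0\})$. By irreducibility, the maximum is one. A further convex combination over all such $B$ gives $\hat\pi\in\Pi_M(\mu,\nu)$ with $\operatorname{spt}\hat\pi_x=\operatorname{spt}\nu$ for $\mu$-a.e. $x$.

We use the absence of a duality gap ([17]; see [5] for the line). It provides real functions $\psi_n\in L^1(\nu)$, $\phi_n\in L^1(\mu)$ and bounded continuous vector fields $\Delta_n$ such that

$$F_n(x,y)=\psi_n(y)-p^n_x(y)\ge0,\qquad p^n_x(y)=\operatorname{Re}(xy^2)+\phi_n(x)+\langle\Delta_n(x),y-x\rangle,$$

and $\int F_n\,d\pi\to0$. The difference $\int F_n\,d\hat\pi-\int F_n\,d\pi$ does not depend on $n$, so $(F_n)$ is bounded in $L^1(\hat\pi)$.

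By Komlós' theorem [14], a bounded sequence in $L^1$ has a subsequence whose Cesàro means converge almost everywhere to a finite limit. Passing to subsequences and then to these means, we may assume that $F_n\to0$ $\pi$-a.e. and $\sup_nF_n<\infty$ $\hat\pi$-a.e.

For $x$ in a set $A$ of full measure, the closure of $G_x=\{y:\sup_nF_n(x,y)<\infty\}$ contains $\operatorname{spt}\nu$. As $\nu$ is not concentrated on a line, the convex hulls of these sets contain a common disc. Moreover $(p^n_{x'}-p^n_x)(y)\le F_n(x,y)$. Lemma 5.2 yields a system such that $y\in K_x$ whenever $F_n(x,y)\to0$. Its potential generates $\pi$.

The description of the supports now follows from Lemma 5.1(1). Applying Lemma 5.1(2) and Lemma 4.1 to the half sum of two minimizers gives uniqueness.

Finally, assume the condition on $\operatorname{spt}\mu$, and let $\pi$ be any martingale coupling generated by a potential $\psi$. Since $\psi<\infty$ $\nu$-a.e., there is a finite subset of $\{\psi<\infty\}$ whose convex hull contains $\operatorname{spt}\mu$. On this subset the functions $\ell_x$, $x\in A\cap\operatorname{spt}\mu$, are uniformly bounded above. Hence so is $\ell_x(x)$. For $\mu$-a.e. $x$,

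$$\int\big(\psi(y)-\operatorname{Re}(xy^2)\big)\,d\pi_x(y)=\ell_x(x).$$

As $\psi$ is bounded below by a quadratic polynomial, we get $\psi\in L^1(\nu)$. For any other martingale coupling the last display holds with "$\ge$". Integrating in $x$ shows that $\pi$ is the minimizer. ∎

## 6. (Counter)examples in the plane

Let $G$ consist of $0$ and the three cube roots of unity. These are the solutions of $y=\bar y^2$.

### 6.1. Splitting in four points

Take $S$ as in (2) with $\nabla\varphi(0)=0$, or take $\varphi=0$. The cost $c_S$ is equivalent to

$$\Phi(x,y)=\operatorname{Re}\big(x(\bar y-y^2)\big)-\varphi(x)|y|^2+K|x|^2 .$$

The map $\nabla_x\Phi(0,y)=y-\bar y^2$ vanishes on $G$, and its differential is invertible there. For large $K$, the Hessian of $\Phi$ in $x$ is positive definite near $\{0\}\times G$. The equation $\nabla_x\Phi=0$ thus defines four diffeomorphisms $y=T_j(x)$ on a small disc $B$ around $0$, and $x$ is the only minimizer of $\Phi(\cdot,T_j(x))$ on $B$.

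Choose smooth positive weights $\lambda_j(x)$ with sum one and $\sum_j\lambda_j(x)T_j(x)=x$. Let $\mu$ be uniform on $B$. The coupling with $\pi_x=\sum_j\lambda_j(x)\delta_{T_j(x)}$ is the only minimizer for its marginals, which are absolutely continuous. So four graphs are needed in Theorems 1.3 and 1.4.

### 6.2. The hypotheses for the cubic cost

Let $\nu$ be uniform on $G$, and let $\mu$ be uniform on a small disc centered at $0$. For every small function $g$ with $\int g\,d\mu=0$, there is a martingale coupling with $\pi_x(\{0\})=\frac14+g(x)$. Since $y^2=\bar y$ on $G$, all martingale couplings satisfy $\int xy^2\,d\pi=\int|x|^2\,d\mu$, and $\mathcal K$ is a single point. Unlike Theorem 1.3, Theorem 1.4 therefore needs an assumption on $\nu$.

Next, let $\mu_1,\nu_1$ be absolutely continuous laws on $\mathbb R$ in convex order, and let $\gamma$ be uniform on $[0,1]$. Martingale couplings of $\mu_1\otimes\gamma$ and $\nu_1\otimes\gamma$ move horizontally, and the minimizer of $\operatorname{Re}(y-x)^3$ is the left-curtain coupling on each horizontal line. Martingale couplings of $\gamma\otimes\mu_1$ and $\gamma\otimes\nu_1$ move vertically, and all have cost zero. So irreducibility cannot be omitted in Theorem 1.5.

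## 7. Nonuniqueness for functions of the distance

We prove Theorem 1.6. Each point $x$ will be sent to one point $T(x)$ and to a circle whose points are equidistant from $x$. Many points will use the same circle, and they can trade mass on it at no cost.

It suffices to treat $d=5$. For larger $d$, take the product of both marginals with the same smooth compactly supported density. Every martingale coupling then leaves the new coordinates unchanged.

Write $c(x,y)=H(q)$ with $q=\frac12|x-y|^2$. If $H'$ is constant, all martingale couplings have the same cost, and we may use the marginals constructed below for $|x-y|$. Otherwise choose $q_0,q_1>0$ with $H'(q_1)>H'(q_0)$. Subtracting an affine function from $H$ gives an equivalent cost, so we may assume that

$$H(q_0)=H'(q_0)=0,\qquad\gamma:=H'(q_1)>0 .$$

Put $r_i=\sqrt{2q_i}$, and choose $\rho\in\,]0,r_0[$ such that

$$\frac{\gamma\rho}{\rho+r_1}+H''(q_1)r_1^2\ne0. \tag{8}$$

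We write $x=(\xi,\omega)$ and $y=(v,w)$ in $\mathbb R^2\times\mathbb R^3$. We further split $w=(w_1,w')\in\mathbb R\times\mathbb R^2$, and similarly for $\omega$. Let $e=(1,0,0)$.

### 7.1. The circles

For parameters $\varepsilon,N>0$, put

$$a=\frac{\varepsilon\rho(\rho+r_1)}{\gamma r_1},\qquad g(w)=a(w_1+\rho)+\frac N2|w+\rho e|^2 .$$

We will first choose $\varepsilon$ small, then $N$ large, and then a small closed ball $B$ around $0\in\mathbb R^5$.

For $w$ near $-\rho e$, the set

$$Z_w=\big\{y=(v,w):\ \tfrac12|y|^2=q_0+\varepsilon\,v\cdot w'+g(w)\big\}$$

is a circle in $\mathbb R^2\times\{w\}$. Its center is $(\varepsilon w',w)$ and its radius is close to $(r_0^2-\rho^2)^{1/2}$. For $y\in Z_w$,

$$q-q_0=v\cdot(\varepsilon w'-\xi)+g(w)-\omega\cdot w+\tfrac12|x|^2. \tag{9}$$

Since $a\ne0$, the equations

$$\varepsilon W'=\xi,\qquad g(W)-\omega\cdot W+\tfrac12|x|^2=0 \tag{10}$$

define a smooth map $W=(W_1,W'):B\to\mathbb R^3$ with $W(0)=-\rho e$. Its differential at the origin is

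$$Px=(-\rho\omega_1/a,\ \xi/\varepsilon),$$

which does not depend on $N$. We work with the equivalent cost

$$\Phi(x,y)=H(q)+\frac\varepsilon2|w-W(x)|^2 .$$

Let $x\in B$, $w\in W(B)$ and $y\in Z_w$. For fixed $x$ and $v$, the right-hand side of (9) is a function of $w$ which vanishes at $W(x)$. If $B$ is small, its gradient on the convex hull of $W(B)$ has norm at most

$$\varepsilon r_0+a+\varepsilon=C_1\varepsilon,$$

where $C_1$ is independent of $\varepsilon$ and $N$. Thus $|q-q_0|\le C_1\varepsilon|w-W(x)|$.

Near $q_0$ we have $H(q)\ge-C_0(q-q_0)^2$. Fix $\varepsilon$ with $C_0C_1^2\varepsilon\le\frac12$. Then, for $x\in B$, $w\in W(B)$ and $y\in Z_w$,

$$\Phi(x,y)\ge0,\quad\text{with equality if }w=W(x). \tag{11}$$

### 7.2. The additional point

We have

$$\nabla_x\Phi(x,y)=H'(q)(x-y)+\varepsilon\,DW(x)^T(W(x)-w). \tag{12}$$

By the choice of $a$, this vanishes at $x=0$, $y=y^*:=(0,r_1e)$.

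Differentiating (10) twice at the origin gives

$$a\,D^2W_1[x,x]=-N|Px|^2+2\omega\cdot Px-|x|^2 .$$

The Hessian of $\Phi(\cdot,y^*)$ at $0$ is therefore the quadratic form

$$\gamma|x|^2+H''(q_1)r_1^2\omega_1^2+\varepsilon|Px|^2+\frac{\gamma r_1}\rho\big(N|Px|^2-2\omega\cdot Px+|x|^2\big).$$

On $\ker P=\{\xi=0,\ \omega_1=0\}$ it equals $\gamma(1+r_1/\rho)|x|^2$. We can thus fix $N$ so large that it is positive definite.

The differential of (12) with respect to $y$ at $(0,y^*)$ is

$$(v,w_1,w')\mapsto-\Big(\gamma v+w',\ \Big[\frac{\gamma\rho}{\rho+r_1}+H''(q_1)r_1^2\Big]w_1,\ \gamma w'\Big).$$

It is invertible by (8). Hence there is a $C^1$ map $T$ on $B$ with $T(0)=y^*$ and $\nabla_x\Phi(x,T(x))=0$. If $B$ is small, each function $\Phi(\cdot,T(x))$ is convex on $B$, so

$$\Phi(x',T(x))\ge\Phi(x,T(x))\qquad\text{for all }x,x'\in B. \tag{13}$$

We claim that $x$ lies in the convex hull of $T(x)$ and $Z_{W(x)}$. By (12), the vector $T(x)-x$ is a combination of the gradients of the components of $W$. By (10), the $\omega$-components of these gradients are multiples of $\omega-W(x)$. The $\mathbb R^3$-component of $T(x)-x$ is therefore $\lambda(x)(\omega-W(x))$, where $\lambda$ is continuous and $\lambda(0)=r_1/\rho>0$.

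It follows that the point

$$m(x)=x-\frac{T(x)-x}{\lambda(x)}$$

lies in the plane of $Z_{W(x)}$. For $x=0$ it is the center of the circle, so for $x\in B$ it is close to the center. As $x=(T(x)+\lambda(x)m(x))/(1+\lambda(x))$, the claim is proved.

### 7.3. Conclusion

Let $\kappa_x$ be the harmonic measure of the circle $Z_{W(x)}$ seen from $m(x)$ within its plane. It has barycenter $m(x)$, and its density with respect to the uniform measure is bounded below, uniformly in $x\in B$. Let $\mu$ have a smooth density supported in $B$, and put

$$\pi_x=\frac{\delta_{T(x)}+\lambda(x)\kappa_x}{1+\lambda(x)} .$$

This defines a martingale coupling of $\mu$ and a compactly supported measure $\nu$. On the support of $\nu$, the norm $|y|$ is close to $r_0$ or to $r_1$, so the two supports are disjoint.

By (11) and (13), every coupling of $\mu$ and $\nu$ concentrated on

$$\{(x,y):\ x\in B,\ y\in Z_{W(x)}\cup\{T(x)\}\}$$

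satisfies $\Phi(x,y)=\min_B\Phi(\cdot,y)$ almost surely. If it is a martingale coupling, it is therefore a minimizer of (1).

Let $\tau_w$ be the signed measure $\cos(2\theta)\,d\theta$ on $Z_w$, where $\theta$ is the polar angle around the center. It annihilates the affine functions. Put

$$u(x)=\omega_2-\mathbb E_\mu[\omega_2\mid W](x).$$

This function is bounded. It is not $\mu$-a.e. zero, because $x\mapsto(W(x),\omega')$ is a diffeomorphism near $0$.

For small $|t|$, the measures

$$\pi^t_x=\pi_x+t\,u(x)\,\tau_{W(x)}$$

are probability measures on $Z_{W(x)}\cup\{T(x)\}$ with barycenter $x$. Since $\mathbb E_\mu[u\mid W]=0$, we have $\int\pi^t_x\,d\mu(x)=\nu$. The couplings $\pi^t$ are thus distinct minimizers, and Theorem 1.6 is proved. ∎

## References

[1] G. Alberti and L. Ambrosio. A geometrical approach to monotone functions in $\mathbb R^n$. *Math. Z.* 230 (1999).

[2] J. Backhoff-Veraguas, M. Beiglböck, M. Huesmann and S. Källblad. Martingale Benamou–Brenier: a probabilistic perspective. *Ann. Probab.* 48 (2020).

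[3] J. Backhoff-Veraguas, M. Beiglböck, W. Schachermayer and B. Tschiderer. Existence of Bass martingales and the martingale Benamou–Brenier problem in $\mathbb R^d$. arXiv:2306.11019.

[4] M. Beiglböck and C. Griessler. A land of monotone plenty. *Ann. Sc. Norm. Super. Pisa Cl. Sci.* 19 (2019).

[5] M. Beiglböck, P. Henry-Labordère and F. Penkner. Model-independent bounds for option prices: a mass transport approach. *Finance Stoch.* 17 (2013).

[6] M. Beiglböck and N. Juillet. On a problem of optimal transport under marginal martingale constraints. *Ann. Probab.* 44 (2016), 42–106.

[7] M. Beiglböck, M. Nutz and N. Touzi. Complete duality for martingale optimal transport on the line. *Ann. Probab.* 45 (2017).

[8] Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. *Comm. Pure Appl. Math.* 44 (1991).

[9] H. De March. Local structure of multi-dimensional martingale optimal transport. arXiv:1805.09469.

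[10] H. De March. Quasi-sure duality for multi-dimensional martingale optimal transport. arXiv:1805.01757.

[11] N. Ghoussoub, Y.-H. Kim and T. Lim. Structure of optimal martingale transport plans in general dimensions. *Ann. Probab.* 47 (2019); arXiv:1508.01806.

[12] P. Henry-Labordère and N. Touzi. An explicit martingale version of the one-dimensional Brenier theorem. *Finance Stoch.* 20 (2016).

[13] A. S. Kechris. *Classical Descriptive Set Theory.* Springer, 1995.

[14] J. Komlós. A generalization of a problem of Steinhaus. *Acta Math. Acad. Sci. Hungar.* 18 (1967).

[15] T. Lim. Optimal martingale transport between radially symmetric marginals in general dimensions. *Stochastic Process. Appl.* 130 (2020).

[16] R. J. McCann. Existence and uniqueness of monotone measure-preserving maps. *Duke Math. J.* 80 (1995).

[17] D. Zaev. On the Monge–Kantorovich problem with additional linear constraints. *Math. Notes* 98 (2015).
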